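# Testing $k$-Monotonicity with $2^{\tilde O(d^{1/4})}$ Queries

Claude

*Autonomous unpublished manuscript*

### (A Faster Descent for Boolean Functions)

**Abstract.** A Boolean function on a grid is *$k$-monotone* if no ascending chain of $k+1$ points carries the values $1,0,1,\dots$. For fixed $k\ge2$ and $\varepsilon$, the best known testers for this property in dimension $d$ make $2^{\tilde O(\sqrt d)}$ queries. So do the best known tolerant testers for ordinary monotonicity. We lower the exponent from $\sqrt d$ to $d^{1/4}$. For fixed $k$ and $\varepsilon$, we prove the following.

1. The distance to $k$-monotonicity on $[n]^d$ can be estimated within $\pm\varepsilon$ with $2^{\tilde O(d^{1/4})}$ non-adaptive queries, for every $n$. This answers a question of Canonne et al. (2016). For $k=1$, it matches the non-adaptive lower bound of Chen et al. (SODA 2024) up to a logarithmic factor in the exponent.
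2. For $k\geq2$ and small $\varepsilon$, non-adaptive testers on $\{0,1\}^d$ need $2^{\Omega(d^{1/4})}$ queries, even with two-sided error and no tolerance.
3. On $\{0,1\}^d$, an adaptive tester achieves one-sided error with $2^{\tilde O(d^{1/4})}$ queries. Non-adaptive one-sided testers are known to need $2^{\Omega(\sqrt d)}$.

Our algorithms write the distance as a convex program, smooth the program with noise, and simulate accelerated gradient descent locally.

## 1 Introduction

Call a chain $x_1\preceq\dots\preceq x_\ell$ *alternating* for $f\colon[n]^d\to\{0,1\}$ if its values are $1,0,1,\dots$. An alternating chain of length $k+1$ is a *violation*, and $f$ is *$k$-monotone* if it has no violation. The case $k=1$ is monotonicity.

Canonne, Grigorescu, Guo, Kumar and Wimmer [CGG+16] introduced the problem of testing this property. On the hypercube, they gave a one-sided non-adaptive tester with $2^{O(\sqrt d\log d\log(1/\varepsilon))}$ queries. On the hypergrid, they gave a partially tolerant tester with $2^{\tilde O(k\sqrt d)}$ queries for constant distance parameters.

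Later work showed that the exponent $\sqrt d$ is necessary for one-sided non-adaptive testers [GKW19] and for testers that only see random samples [Bla24]. To our knowledge, it has not been improved for any kind of tester when $k\ge2$, nor for fully tolerant testers when $k=1$. We show that it can be, and we determine the right exponent for non-adaptive testers.

### 1.1 Our results

Throughout, $k\geq1$, $0<\varepsilon\le1/2$, and
$$Q(d,k,\varepsilon)=(kd/\varepsilon)^{O\left((k/\varepsilon)^{3/2}\,d^{1/4}\right)}.$$

#### 1.1.1 Testing $k$-monotonicity on the hypercube $\{0,1\}^d$

**Theorem 1.1.** *For functions $f\colon\{0,1\}^d\to\{0,1\}$, there exist*

1. *a non-adaptive algorithm that makes $Q(d,k,\varepsilon)$ queries and, with probability at least $2/3$, estimates the distance of $f$ to $k$-monotonicity within $\pm\varepsilon$;*
2. *a one-sided adaptive $\varepsilon$-tester for $k$-monotonicity that makes $Q(d,k,\varepsilon)$ queries.*

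The first item gives a fully tolerant tester for any $\varepsilon_1<\varepsilon_2$, by taking $\varepsilon=(\varepsilon_2-\varepsilon_1)/3$. For constant $\varepsilon$, both items use fewer queries than [CGG+16, Theorem 1.2] whenever $k=o(d^{1/6})$. Each item gives up one of the two features of that tester, and by [GKW19] this is unavoidable.

The exponent $1/4$ is optimal for non-adaptive algorithms. For tolerant testing with $k=1$, the lower bound is due to Chen, De, Li, Nadimpalli and Servedio [CDL+24a]. They asked where between $2^{d^{1/4}}$ and $2^{\sqrt d}$ the truth lies, and Theorem 1.1 answers this. For $k\ge2$, we prove the lower bound without any tolerance.

**Theorem 1.2.** *There is an absolute constant $c_*>0$ such that the following holds for large $d$. If $2\le k\le c_*\sqrt d$ and $d^{-1/2}\le\varepsilon\le c_*$, then every non-adaptive, possibly two-sided, $\varepsilon$-tester for $k$-monotonicity on $\{0,1\}^d$ makes $2^{\Omega(d^{1/4}/\sqrt\varepsilon)}$ queries.*

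The two-sided lower bound of $d^{\Omega(k)}$ asked for in [CGG+16] follows, for non-adaptive testers and $2\le k\le d^{1/4}/\log d$.

| Task | Previous upper bound | Previous lower bound | This work |
|---|---|---|---|
| $k=2$, two-sided, non-adaptive | $2^{\tilde O(\sqrt d)}$ [CGG+16] | polynomial [CGG+16] | $2^{\tilde\Theta(d^{1/4})}$ |
| $k=2$, one-sided, adaptive | $2^{\tilde O(\sqrt d)}$ [CGG+16] | polynomial [CGG+16, CCC+25] | $2^{\tilde O(d^{1/4})}$ |
| $k=1$, tolerant, non-adaptive | $2^{\tilde O(\sqrt d)}$ [HY22, LV23] | $2^{\Omega(d^{1/4})}$ [CDL+24a] | $2^{\tilde O(d^{1/4})}$ |

*Table 1: Query complexity on $\{0,1\}^d$, for small constant distance parameters.*

#### 1.1.2 Testing $k$-monotonicity on the hypergrid $[n]^d$

Canonne et al. asked whether $2^{o_k(\sqrt d)}$ queries suffice to test $k$-monotonicity, tolerantly or not, on the hypergrid. They do.

**Theorem 1.3.** *For every $n$, a non-adaptive algorithm with $Q(d,k,\varepsilon)$ queries estimates the distance of $f\colon[n]^d\to\{0,1\}$ to $k$-monotonicity within $\pm\varepsilon$, with probability at least $2/3$.*

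The best previous bound was $(kd/\varepsilon)^{O(k\sqrt d/\varepsilon^2)}$, due to Harms and Yoshida [HY22]. The same method applies to three neighboring problems.

**Corollary 1.4.** *With $Q(d,1,\varepsilon)$ non-adaptive queries and two-sided error, one can*

1. *estimate the $L_1$ distance of $f\colon[n]^d\to[0,1]$ to monotonicity within $\pm\varepsilon$;*
2. *estimate the distance of $f\colon\{0,1\}^d\to\{0,1\}$ to unateness within $\pm\varepsilon$;*
3. *$\varepsilon$-test whether $f\colon\{0,1\}^d\to\{0,1\}$ is the indicator of an intersecting family.*

Item 1 improves [CGG+16, Theorem 1.9]. For small constant $\varepsilon$, items 2 and 3 match the non-adaptive $2^{\Omega(d^{1/4})}$ lower bounds of [CDL+24a] and [CDL+24b], up to a logarithmic factor in the exponent.

### 1.2 Proofs overview and technical contribution

**Two square roots.** The distance to $k$-monotonicity is the value of a linear program over $k$ nested monotone functions. We replace the monotonicity constraints by a quadratic penalty $\Phi$ that only examines axis-parallel lines. A dimension-free directed Poincaré inequality shows that a penalty weight independent of $d$ suffices.

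The smoothness constant of $\Phi$ is of order $d$. However, a monotone function barely changes under noise of rate about $1/\sqrt d$, so we may apply this noise before charging the penalty. This lowers the smoothness constant to about $\sqrt d$. Accelerated gradient descent then needs only about $d^{1/4}$ iterations.

**Local simulation.** We replace the noise by an average of polynomially many fixed shifts. Each iteration then updates a point from the values at polynomially many other points. The final iterate at a given point therefore depends on $d^{O(d^{1/4})}$ values of $f$, and sampling estimates the objective.

**From flows to violations.** If $f$ is far from $k$-monotone, the averaged gradients form a dual solution, which is a family of upward flows on the hypercube. Walking backwards along these flows extends alternating chains until one becomes a violation.

### 1.3 Discussion and open problems

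We do not determine the complexity of adaptive testing, where the known lower bounds for constant $k$ and $\varepsilon$ remain polynomial.

> *Can $2$-monotonicity be tested with $2^{d^{o(1)}}$ adaptive queries?*

For non-adaptive testers, our two exponents differ by a logarithmic factor and in their dependence on $k$ and $\varepsilon$.

> *Is the factor $(k/\varepsilon)^{3/2}$ in the exponent necessary?*

### 1.4 Related work

For $k=1$ and constant $\varepsilon$, non-tolerant testing takes $\tilde O(\sqrt d)$ queries [KMS18], and this is nearly optimal even with adaptivity [CCC+25]. Tolerant testers in high dimension have come from agnostic learning and local correction [CGG+16, HY22, LRV22, LV23]. The closest in spirit to ours is the tolerant junta tester of Nadimpalli and Patel [NP24], which also saves a square root in the exponent through local estimation, by different means.

Several of our ingredients are known.

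- The decomposition into monotone layers goes back to Markov (see [BCO+15]). Optimizing over nested layers is standard for minimum cuts [Ish03].
- The influence bound is from [BT96]. Its extension to grids, and the coarsening of grids, are in [CGG+16].
- On the hypercube, Lemma 2.2(i) is the directed Poincaré inequality of Fei and Ferreira Pinto [FF25]. Our proof for grids is a variant of the gradient-flow approach of [Fer24, FF25].
- Sparsification by random shifts is from [AR94], and local simulation of a few-round algorithm is from [PR07].
- The descent method is a standard form [Tse08, Lan12] of Nesterov's [Nes83].
- Theorem 1.2 adapts the construction with control and action variables of [PRW22, CDL+24a, CDL+24b].

Our main contribution is the smoothed program, together with the fact that about $d^{1/4}$ local rounds solve it and its dual.

### 1.5 Organization of the paper

Section 2 fixes notation and states two structural lemmas, which are proved in Appendix A. Section 3 develops the local optimization algorithm. Section 4 treats the hypercube, Section 5 the hypergrid, and Section 6 the applications.

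## 2 Preliminaries

We write $[m]=\{0,\dots,m-1\}$. Expectations, inner products and norms on $[m]^d$ use the uniform probability measure, and $\|\cdot\|$ is the $L_2$ norm. For a $k$-tuple of functions, $\|u\|^2=\sum_j\|u_j\|^2$. We write $t^+=\max(t,0)$ and $t^-=\max(-t,0)$.

**Property testing.** The distance between Boolean functions is $\operatorname{dist}(f,g)=\Pr[f\ne g]$. An *$\varepsilon$-tester* accepts functions with the property and rejects functions at distance at least $\varepsilon$ from it, each with probability at least $2/3$. It is *one-sided* if it always accepts functions with the property, and *non-adaptive* if its queries do not depend on earlier answers. A *tolerant* tester must distinguish distance at most $\varepsilon_1$ from distance at least $\varepsilon_2$.

**A linear program.** For $f\colon[m]^d\to[0,1]$, let $\Delta_k(f)$ be the minimum of $\|f-g\|_1$ over $k$-monotone Boolean $g$. For every Boolean $g$,
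$$\|f-g\|_1=\mathbb Ef+\langle1-2f,g\rangle.\tag{1}$$
Let $\mathcal B$ be the convex set of tuples $u=(u_1,\dots,u_k)$ with $1\ge u_1\ge\dots\ge u_k\ge0$ pointwise. Given costs $c_1,\dots,c_k\colon[m]^d\to[-1,1]$, define
$$\operatorname{opt}(c)=\min\Big\{\sum_j\langle c_j,u_j\rangle:\ u\in\mathcal B,\ \text{every }u_j\text{ monotone}\Big\}.$$

**Lemma 2.1.** *A Boolean function is $k$-monotone if and only if it equals $\sum_j(-1)^{j-1}u_j$ for some $u\in\mathcal B$ with Boolean monotone entries. The minimum defining $\operatorname{opt}(c)$ is attained at such a tuple. Hence, for $c_j=(-1)^{j-1}(1-2f)$,*
$$\Delta_k(f)=\mathbb Ef+\operatorname{opt}(c).$$

**A penalty.** Let $\mathcal K_i$ be the closed convex cone of real functions that are non-decreasing in coordinate $i$, and let $\Pi_i$ be the nearest-point projection onto it. This projection acts separately on each line in direction $i$. Put
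$$\Phi(v)=\tfrac12\sum_{i=1}^d\|v-\Pi_iv\|^2 .$$
The function $\Phi$ is convex and continuously differentiable, with $\nabla\Phi(v)=\sum_i(v-\Pi_iv)$. Let $E_i$ average over coordinate $i$, let $D_i=I-E_i$, and let $\mathcal E(h)=\sum_i\|D_ih\|^2$.

**Lemma 2.2.** *For all $v,h\colon[m]^d\to\mathbb R$:*

- *(i) some monotone $w$ satisfies $\|v-w\|^2\le2\Phi(v)$;*
- *(ii) $\Phi(v+h)\le\Phi(v)+\langle\nabla\Phi(v),h\rangle+\frac12\mathcal E(h)$.*

## 3 Local optimization over monotone functions

All our upper bounds rest on the following result. When adding points, we identify $[m]^d$ with $\mathbb Z_m^d$, where $m\geq 2$.

**Proposition 3.1.** *Let $0<\delta\le1/2$. There is an algorithm that estimates $\operatorname{opt}(c)$ within $\pm\varepsilon$ with probability at least $1-\delta$. It reads $c$ only on $\operatorname{poly}(kd/\varepsilon)\log(1/\delta)$ independent uniform translates of a fixed set of size $(kmd/\varepsilon)^{O((k/\varepsilon)^{3/2}d^{1/4})}$.*

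We use the parameters
$$s=\frac{\varepsilon}{8k\sqrt d},\qquad\lambda=\frac{4k}\varepsilon,\qquad L=\frac\lambda s,\qquad T=\left\lceil16(k/\varepsilon)^{3/2}d^{1/4}\right\rceil .$$
They satisfy $2Lk/T^2\le\varepsilon/4$.

### 3.1 A smooth relaxation

Let $N=\prod_i(I-sD_i)$ be the noise operator that resamples each coordinate independently with probability $s$. It preserves monotonicity. Each factor is an $L_1$ contraction, so telescoping gives
$$\|Nh-h\|_1\le s\sum_i\|D_ih\|_1.\tag{2}$$

**Claim 3.2.** *If $u\colon[m]^d\to[0,1]$ is monotone, then $\|Nu-u\|_1\le s\sqrt d$.*

*Proof.* Let $x'$ be $x$ with coordinate $i$ resampled. Let $\sigma(a)=\mathbb E_{b\in[m]}\operatorname{sgn}(a-b)$, which has mean zero and absolute value at most $1$. By monotonicity and symmetry,
$$\|D_iu\|_1\le\mathbb E\big[(u(x)-u(x'))\operatorname{sgn}(x_i-x_i')\big]=\mathbb E\big[(2u(x)-1)\sigma(x_i)\big].$$
The sum over $i$ is at most $\|\sum_i\sigma(x_i)\|\le\sqrt d$. Now apply (2). ∎

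**Claim 3.3.** *There are $R=\lceil4s^{-4}\ln(8m^d)\rceil$ points $\eta_1,\dots,\eta_R$ such that the operator $Sh(x)=\frac1R\sum_rh(x+\eta_r)$ satisfies, for all $h$,*
$$\|Sh-Nh\|\le s^2\|h\|\qquad\text{and}\qquad\mathcal E(Sh)\le\|h\|^2/s.$$

*Proof.* We have $Nh(x)=\mathbb E_\eta h(x+\eta)$, where each coordinate of $\eta$ is independently uniform with probability $s$ and zero otherwise. Draw the $\eta_r$ independently from this distribution.

Both $S$ and $N$ are diagonal in the basis of characters of $\mathbb Z_m^d$. Each eigenvalue of $S$ is an average of $R$ independent unit complex numbers, whose mean is the corresponding eigenvalue of $N$. By Hoeffding's inequality for the real and imaginary parts, the two eigenvalues differ by more than $s^2$ with probability at most $4e^{-Rs^4/4}\le m^{-d}/2$. A union bound gives a choice satisfying the first inequality.

Let $|\alpha|$ count the nonzero coordinates of a frequency $\alpha$. Then $\mathcal E(h)=\sum_\alpha|\alpha||\hat h(\alpha)|^2$, and $N$ has eigenvalues $(1-s)^{|\alpha|}$. Since $r(1-s)^{2r}\le1/(2es)$ for all $r\geq0$,
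$$\mathcal E(Sh)^{1/2}\le\mathcal E(Nh)^{1/2}+\sqrt d\,\|Sh-Nh\|\le\big((2es)^{-1/2}+\tfrac18\big)\|h\|\le s^{-1/2}\|h\|.\qquad∎$$

Fix such an operator $S$. It does not depend on $c$. Our objective is the convex function
$$F(u)=\sum_{j=1}^k\Big(\langle c_j,Su_j\rangle+\lambda\Phi(Su_j)\Big).$$
By Lemma 2.2(ii) and Claim 3.3,
$$F(u+h)\le F(u)+\langle\nabla F(u),h\rangle+\tfrac L2\|h\|^2.\tag{3}$$

**Claim 3.4.** $\operatorname{opt}(c)-\varepsilon/8\le\min_{\mathcal B}F\le\operatorname{opt}(c)+9\varepsilon/32$.

*Proof.* Let $u\in\mathcal B$ and $v_j=Su_j$, so that $v\in\mathcal B$. Lemma 2.2(i) gives monotone functions $w_j$ with
$$\|w_j-v_j\|_1\le\sqrt{2\Phi(v_j)}\le\lambda\Phi(v_j)+\frac1{2\lambda}.$$
Clip the $w_j$ to $[0,1]$, and sort their values in decreasing order at each point. Both operations preserve monotonicity. Neither increases $\sum_j\|w_j-v_j\|_1$, because $v$ is already sorted and takes values in $[0,1]$. The result is feasible for $\operatorname{opt}(c)$. As $|c_j|\le1$, we get $\operatorname{opt}(c)\le F(u)+k/(2\lambda)=F(u)+\varepsilon/8$.

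Conversely, let $u$ attain $\operatorname{opt}(c)$. Claims 3.2 and 3.3 give
$$\|Su_j-u_j\|_1\le s\sqrt d+s^2\le\frac{\varepsilon}{4k}.$$
Since $Nu_j$ is monotone, $\Phi(Su_j)\le\frac d2\|Su_j-Nu_j\|^2\le ds^2/2$. Therefore $F(u)\le\operatorname{opt}(c)+\varepsilon/4+k\lambda ds^2/2$, and the last term equals $\varepsilon/32$. ∎

### 3.2 Running the descent locally

**Algorithm 1 (accelerated descent).** Set $u^0=z^0=0$. For $t=1,\dots,T$, let $\theta_t=2/(t+1)$ and
$$\begin{aligned}
y^t&=(1-\theta_t)u^{t-1}+\theta_tz^{t-1},\\
z^t&=\operatorname{Proj}_{\mathcal B}\big(z^{t-1}-\tfrac t{2L}\nabla F(y^t)\big),\\
u^t&=(1-\theta_t)u^{t-1}+\theta_tz^t.
\end{aligned}$$

All iterates lie in $\mathcal B$. Let $\ell_t(w)=F(y^t)+\langle\nabla F(y^t),w-y^t\rangle$, which is at most $F(w)$ by convexity. Let $\alpha_t=2t/(T(T+1))$, so that $\sum_t\alpha_t=1$. The next claim is the usual convergence bound. We include its proof because we need this form in Section 4.

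**Claim 3.5.** *For every $w\in\mathcal B$, we have $F(u^T)\le\sum_t\alpha_t\ell_t(w)+\varepsilon/4$.*

*Proof.* We have $u^t-y^t=\theta_t(z^t-z^{t-1})$ and $\theta_t/2\le1/t$. So (3) gives
$$F(u^t)\le(1-\theta_t)F(u^{t-1})+\theta_t\Big(\ell_t(z^t)+\tfrac Lt\|z^t-z^{t-1}\|^2\Big).$$
The point $z^t$ minimizes $\ell_t(z)+\frac Lt\|z-z^{t-1}\|^2$ over $\mathcal B$. By strong convexity, the expression in large parentheses is at most
$$\ell_t(w)+\tfrac Lt\big(\|w-z^{t-1}\|^2-\|w-z^t\|^2\big).$$
Multiply by $t(t+1)$ and sum over $t$. The terms telescope to
$$T(T+1)F(u^T)\le\sum_t2t\,\ell_t(w)+2L\|w\|^2 .$$
Finally, $\|w\|^2\le k$ and $2Lk/T^2\le\varepsilon/4$. ∎

Let $\Gamma$ be the set of points $\eta+\eta'+ae_i$, where $\eta,\eta'\in\{0,\pm\eta_1,\dots,\pm\eta_R\}$, $a\in\mathbb Z_m$ and $1\le i\le d$. Then $0\in\Gamma$ and $|\Gamma|=\operatorname{poly}(kmd/\varepsilon)$. Write $t\Gamma$ for the $t$-fold sumset, which has at most $|\Gamma|^t$ elements.

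**Claim 3.6.** *The values $y^t(x)$, $z^t(x)$ and $u^t(x)$ are determined by the restriction of $c$ to $x+t\Gamma$.*

*Proof.* We have
$$(\nabla F(y))_j=S^*\Big(c_j+\lambda\sum_i(Sy_j-\Pi_iSy_j)\Big),\qquad\text{where } S^*h(x)=\tfrac1R\sum_rh(x-\eta_r).$$
So the gradient at $x$ depends only on $c$ and $y$ on $x+\Gamma$. Projection onto $\mathcal B$ acts separately at each point. The claim follows by induction on $t$. ∎

*Proof of Proposition 3.1.* Claims 3.4 and 3.5 give $|F(u^T)-\operatorname{opt}(c)|\le17\varepsilon/32$. Moreover $F(u^T)=\mathbb E_x\psi(x)$, where
$$\psi=\sum_j\Big(c_j\cdot Su_j^T+\frac\lambda2\sum_i\big(Su^T_j-\Pi_iSu^T_j\big)^2\Big).$$
The projections $\Pi_i$ preserve the range $[0,1]$, by (8) in Appendix A. Hence $|\psi|\le k+k\lambda d/2$. By Hoeffding's inequality, averaging $\psi$ over $\operatorname{poly}(kd/\varepsilon)\log(1/\delta)$ uniform points estimates $F(u^T)$ within $\pm\varepsilon/4$ with probability at least $1-\delta$. By Claim 3.6, each value $\psi(x)$ can be computed exactly from $c$ on $x+(T+1)\Gamma$. ∎

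## 4 On the Boolean hypercube

### 4.1 Upper bounds: proof of Theorem 1.1

The first item follows from Lemma 2.1 and Proposition 3.1 with $m=2$. We estimate each of $\mathbb Ef$ and $\operatorname{opt}(c)$ within $\pm\varepsilon/2$, with failure probability at most $1/10$.

For the second item, keep the notation of Section 3, with $m=2$ and $c_j=(-1)^{j-1}(1-2f)$. Here $S^*=S$. We may assume $k\le\sqrt d$, since otherwise $T>d$ and we can read all of $f$.

A *flow* assigns a non-negative weight to each upward edge of the cube. Its *net outflow* is $q(x)=\operatorname{out}(x)-\operatorname{in}(x)$, and $\mathbb Eq=0$. The tester relies on three claims, which we prove after analyzing it.

**Claim 4.1.** *If a uniformly random maximal chain contains a violation with probability at most $1/d$, then $\|Sf-f\|_1\le\varepsilon/4$.*

**Claim 4.2.** *Every $f$ determines $k$ flows, whose weights on the edges at $x$ depend only on $f$ on $x+(T+1)\Gamma$. If $\Delta_k(f)\ge\varepsilon$ and $\|Sf-f\|_1\le\varepsilon/4$, then their net outflows $q_1,\dots,q_k$ satisfy $\mathbb Eq_j^-\le2$ and*
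$$\operatorname{dist}(f,\phi\bmod2)+\sum_j\langle q_j,\mathbf 1[\phi\ge j]\rangle\ge\varepsilon/4\tag{4}$$
*for every function $\phi\colon\{0,1\}^d\to\{0,\dots,k\}$.*

**Claim 4.3.** *For a flow with net outflow $q$, there is a downward random walk that reads only the weights of edges at the vertices it visits. Its endpoint $W(y)\preceq y$, when started at $y$, satisfies for every function $h$*
$$\langle q,h\rangle=\mathbb E_{y,W}\big[q^-(y)\,\big(h(W(y))-h(y)\big)\big].$$

**The tester.** Let $J=\lceil16k^2/\varepsilon\rceil$. For each point $y$, each $j\le k$ and each round $r\le J$, let $W_{j,r}(y)$ be an independent endpoint of the walk for flow $j$. These endpoints are sampled only when needed. Put $\phi_0=f$. Let $\phi_r(y)$ be the least integer congruent to $f(y)$ modulo $2$ that is at least
$$\max\big\{\phi_{r-1}(y),\ \phi_{r-1}(W_{1,r}(y)),\ \dots,\ \phi_{r-1}(W_{k,r}(y))\big\}.$$

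1. Query $2d$ independent uniformly random maximal chains.
2. Repeat $\lceil16/\varepsilon\rceil$ times, with fresh randomness: pick a uniform $y$ and evaluate $\phi_J(y)$ recursively.
3. Reject if and only if the queried points contain a violation.

*Proof of Theorem 1.1, item 2.* The tester is one-sided by construction.

*Query complexity.* One evaluation of $\phi_J$ uses at most $k(k+1)^J$ walks, each costing at most $(d+1)|\Gamma|^{T+1}$ queries. Since $k\le\sqrt d$, we have $J=O(T)$. The total is $Q(d,k,\varepsilon)$.

*Soundness.* By induction on $r$, evaluating $\phi_r(y)$ reveals an alternating chain of length $\phi_r(y)$ whose points are all $\preceq y$. Indeed, when the maximum above has the wrong parity, $y$ itself extends the corresponding chain. So the tester rejects whenever it finds $\phi_J(y)>k$.

Suppose $\Delta_k(f)\ge\varepsilon$. If the hypothesis of Claim 4.1 fails, step 1 finds a violation with probability at least $1-e^{-2}$. Otherwise, Claim 4.2 applies. Let $\beta=\Pr[\phi_J(y)>k]$, over $y$ and the walks, and put
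$$\bar\phi_r=\min(\phi_r,k),\qquad\Psi_r=\sum_j\langle q_j^-,\bar\phi_r\rangle\in[0,2k^2].$$
For every $j$ and $y$,
$$\bar\phi_r(y)-\bar\phi_{r-1}(y)\ \ge\ \mathbf 1[\bar\phi_{r-1}(W_{j,r}(y))\ge j]-\mathbf 1[\bar\phi_{r-1}(y)\ge j].$$
Multiply by $q_j^-(y)$, sum over $j$, and average over $y$ and the walks of round $r$. Conditioned on the earlier rounds, Claim 4.3 and (4) give
$$\mathbb E[\Psi_r-\Psi_{r-1}]\ \ge\ \sum_j\langle q_j,\mathbf 1[\bar\phi_{r-1}\ge j]\rangle\ \ge\ \varepsilon/4-\Pr_y[\phi_{r-1}(y)>k].$$
Since $\phi_{r-1}\le\phi_J$, averaging over all walks and summing over $r$ yields $2k^2\ge J(\varepsilon/4-\beta)$. Thus $\beta\ge\varepsilon/8$, and step 2 finds a violation with probability at least $1-e^{-2}>2/3$. ∎

*Proof of Claim 4.1.* Let $\pi_\ell$ be the fraction of edges between levels $\ell$ and $\ell+1$ on which $f$ changes value. Then $\sum_\ell\pi_\ell$ is the expected number of changes along a random maximal chain. A chain without a violation has at most $k$ changes, so this expectation is at most $k+1\le2k$. Using $\binom{d-1}\ell2^{1-d}\le d^{-1/2}$,
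$$\sum_i\|D_if\|_1=\frac d2\sum_\ell\binom{d-1}\ell2^{1-d}\pi_\ell\le k\sqrt d.$$
By (2) and Claim 3.3, $\|Sf-f\|_1\le\varepsilon/8+s^2\le\varepsilon/4$. ∎

*Proof of Claim 4.2.* Put $p_j=\lambda\sum_t\alpha_t\nabla\Phi(Sy_j^t)$. Convexity gives $\Phi(v)-\langle\nabla\Phi(v),v\rangle\le\Phi(0)=0$. Hence $\sum_t\alpha_t\ell_t(w)\le\sum_j\langle c_j+p_j,Sw_j\rangle$, and Claims 3.4 and 3.5 imply
$$\operatorname{opt}(c)\le\sum_j\langle c_j+p_j,Sw_j\rangle+3\varepsilon/8\qquad\text{for all }w\in\mathcal B.\tag{5}$$

Let $\chi_i(x)=1-2x_i$. On the cube,
$$(v-\Pi_iv)(x)=\tfrac12\chi_i(x)\big(v(x^{i\to0})-v(x^{i\to1})\big)^+ .$$
So $p_j=\sum_i\chi_i\xi_{j,i}$, where $\xi_{j,i}$ takes values in $[0,\lambda/2]$ and does not depend on $x_i$. Flow $j$ assigns weight $(1-s)S\xi_{j,i}(x)$ to the edge in direction $i$ at $x$. Claim 3.6 gives the stated locality.

The net outflow is $q_j=(1-s)\sum_i\chi_iS\xi_{j,i}$, whereas $Np_j=(1-s)\sum_i\chi_iN\xi_{j,i}$. Two applications of Claim 3.3 give
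$$\|q_j-Sp_j\|\le\|q_j-Np_j\|+\|Np_j-Sp_j\|\le s^2d\lambda=\frac{\varepsilon}{16k}.$$

Now take $w_j=\mathbf 1[\phi\ge j]$ and $g=\phi\bmod2=\sum_j(-1)^{j-1}w_j$. By (1),
$$\sum_j\langle c_j,Sw_j\rangle=\langle1-2Sf,g\rangle=\|Sf-g\|_1-\mathbb Ef.$$
Substituting into (5) and using Lemma 2.1,
$$\varepsilon\le\Delta_k(f)\le\operatorname{dist}(f,g)+\frac\varepsilon4+\sum_j\langle q_j,w_j\rangle+\frac\varepsilon{16}+\frac{3\varepsilon}8 .$$
This proves (4).

Finally, let $P_j=q_1+\dots+q_j$, with $P_0=0$. Applying (4) to $\phi=j\cdot\mathbf 1[P_j<0]$ gives $\mathbb EP_j^-\le1$. As $\mathbb EP_j=0$, also $\mathbb EP_j^+\le1$. Since $q_j^-\le P_j^-+P_{j-1}^+$, we get $\mathbb Eq_j^-\le2$. ∎

*Proof of Claim 4.3.* Put $\tau(x)=\operatorname{in}(x)+q^+(x)=\operatorname{out}(x)+q^-(x)$. At $x$, the walk stops with probability $q^+(x)/\tau(x)$. It descends each incoming edge with probability equal to the weight of that edge divided by $\tau(x)$. If $\tau(x)=0$, it stops.

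Start mass $q^-(y)$ at every $y$. By induction from the top level, the mass visiting $x$ is $q^-(x)+\operatorname{out}(x)=\tau(x)$. So the mass stopping at $x$ is $q^+(x)$, and the identity follows from $q=q^+-q^-$. ∎

### 4.2 Lower bound: proof of Theorem 1.2

Adding a dummy variable preserves the distance to $k$-monotonicity, so we may assume $d=2a$. Let $c_0>0$ be an absolute constant such that, for large $a$, each Hamming weight within $\sqrt a$ of $a/2$ has probability at least $c_0/\sqrt a$ in $\{0,1\}^a$. Set
$$\kappa=\lfloor k/2\rfloor,\qquad h=\left\lfloor\frac{\sqrt a}{4\kappa}\right\rfloor,\qquad b=\left\lceil\frac{800\,\varepsilon\sqrt a}{c_0^2}\right\rceil,\qquad w=\left\lfloor\frac a{2b}\right\rfloor .$$
For small enough $c_*$, we have $h\ge1$, $b\le\sqrt a/2$ and $w=\Omega(\sqrt d/\varepsilon)$.

**Action variables.** In each pair of coordinates $\{2i-1,2i\}$, choose one uniformly and independently for the *action set* $A$. Put the other in the *control set* $C$.

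Let $I_0$ and $I_1$ be the intervals of $2\kappa h$ consecutive integers starting at $\lceil a/2-\sqrt a\rceil$ and $\lceil a/2+\sqrt a/2\rceil$, respectively. They lie within $\sqrt a$ of $a/2$ and are at least $\sqrt a$ apart. Cut each into $2\kappa$ *strips* of $h$ consecutive integers, numbered from $1$. For $\nu\in\{0,1\}$ and $z\in\{0,1\}^A$, let $g_\nu(z)=1$ exactly when $|z|$ lies in an odd-numbered strip of $I_\nu$.

**Control variables.** The *band* consists of the $y\in\{0,1\}^C$ with $\lceil a/2\rceil\le|y|<\lceil a/2\rceil+b$. Draw $2^w$ independent terms, each the conjunction of $w$ variables chosen uniformly from $C$ with replacement. *Cell $j$* consists of the points in the band that satisfy term $j$ and no other term.

Draw independent uniform bits $\nu_j$. When $x_C$ is in cell $j$, define
$$f_{\rm yes}(x)=g_{\nu_j}(x_A),\qquad f_{\rm no}(x)=\nu_j\cdot(g_0\vee g_1)(x_A).$$
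Both functions vanish when $x_C$ is in no cell. Call $(x,x')$ a *bad pair* if $x_C$ and $x_C'$ are in the same cell, $|x_A|\in I_0$ and $|x'_A|\in I_1$.

**Claim 4.4.** *The function $f_{\rm yes}$ is always $k$-monotone, and $\Delta_k(f_{\rm no})\ge\varepsilon$ with probability at least $1/100$.*

**Claim 4.5.** *Any fixed pair is bad with probability at most $4e^{-\sqrt w/8}$.*

*Proof of Theorem 1.2.* Repeat the tester a constant number of times, so that its error is at most $1/1000$, and let $q$ be the resulting number of queries. By Claim 4.4, its rejection probabilities on $f_{\rm no}$ and $f_{\rm yes}$ differ by at least $1/200$.

Fix the query set, the partition and the terms, and suppose no two queries form a bad pair. Then the queries in each cell meet at most one interval $I_\nu$. Under either distribution, their answers are given by $g_\nu$ with probability $1/2$ and are all zero otherwise, independently across cells. The two distributions of answers are therefore identical. Claim 4.5 now gives $4q^2e^{-\sqrt w/8}\ge1/200$, so $q=2^{\Omega(\sqrt w)}$. ∎

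*Proof of Claim 4.4.* A violation for $f_{\rm yes}$ would contain an alternating chain of length $2\kappa+1$. Both ends of this chain have value $1$, so both lie in cells. The top end satisfies the term of the bottom end, so they lie in the same cell $j$, and so does every point between them. Two of the $\kappa+1$ ones then lie in the same strip of $I_{\nu_j}$, with a zero between them. This is impossible.

Next we show $\Delta_k(g_0\vee g_1)\ge c_0/8$. Fix $r\in\{1,\dots,h\}$ and a maximal chain in $\{0,1\}^A$, and take its point at the $r$-th weight of each strip. The values at these points form $2\kappa$ consecutive pairs $(1,0)$. A $k$-monotone function agrees with at most $\kappa$ of the pairs, since $2\kappa+2\ge k+1$. So it errs on at least $\kappa$ of the points. Averaging over chains and summing over $r$ gives distance at least $\kappa h\,c_0/\sqrt a\ge c_0/8$.

A point in the band satisfies a given term with probability $p$, where
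$$2^{-w}\le p\le2^{-w}(1+2b/a)^w\le e\,2^{-w}.$$
It therefore lies in a cell with probability $2^wp(1-p)^{2^w-1}\ge e^{-3}$, for large $w$.

Let $\mu\ge c_0b/\sqrt a$ be the measure of the band, and let $X\le\mu$ be the total measure of the cells with $\nu_j=1$. Then $\mathbb EX\ge\mu/50$, so $X\ge\mu/100$ with probability at least $1/100$. Fixing $x_C$ preserves $k$-monotonicity. Hence, in this event, $\Delta_k(f_{\rm no})\ge Xc_0/8\ge\varepsilon$. ∎

*Proof of Claim 4.5.* Let $v=x'-x$ and $\rho=\sum_i|v_i|$; we may assume $\rho\geq1$. Let $\sigma_i=1$ for $i\in A$ and $\sigma_i=-1$ for $i\in C$. We bound the probability in two ways.

First, a bad pair has $\sum_i\sigma_iv_i\ge\sqrt a-b\ge\sqrt a/2$. This sum has independent signs and coefficients $v_{2i-1}-v_{2i}$, whose squares total at most $2\rho$. By Hoeffding's inequality, the pair is bad with probability at most $e^{-a/(16\rho)}$.

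Second, apply Hoeffding's inequality to $\sum_i\sigma_i|v_i|$. Except with probability $e^{-\rho/8}$, the points $x_C$ and $x'_C$ differ in at least $\rho/4$ coordinates. If they do, and both lie in the band, then they share at most $a/2+b-\rho/8$ ones. They then satisfy a common term with probability at most
$$\Big(1+\frac{2b}a-\frac\rho{4a}\Big)^w\le e\cdot e^{-w\rho/(4a)}.$$
Since $w\le a/2$, the pair is bad with probability at most $4e^{-w\rho/(4a)}$.

The exponents $a/(16\rho)$ and $w\rho/(4a)$ have product $w/64$. So one of them is at least $\sqrt w/8$. ∎

## 5 On the high-dimensional grid

To prove Theorem 1.3, we coarsen the grid to side length $m=\lceil4kd/\varepsilon\rceil$.

We may assume that $m$ divides $n$. To see this, replace $f$ by $f'(x)=f(\lfloor x/m\rfloor)$ on $[nm]^d$. Lifting a closest $k$-monotone function shows $\Delta_k(f')\le\Delta_k(f)$. The reverse inequality holds because $[nm]^d$ splits into subgrids $r+m[n]^d$, for $r\in[m]^d$, on each of which $f'$ is a copy of $f$.

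Divide $[n]^d$ into $m^d$ equal cubical blocks. Let $\bar f\colon[m]^d\to[0,1]$ record the average of $f$ on each block. The next lemma uses the diagonal chains of [CGG+16, Lemma 6.1].

**Lemma 5.1.** $\Delta_k(f)\le\Delta_k(\bar f)\le\Delta_k(f)+kd/m$.

*Proof.* A $k$-monotone $g$ on $[m]^d$ lifts to a $k$-monotone function that is constant on blocks. By (1), the distance of the lift to $f$ is $\|\bar f-g\|_1$. This gives the first inequality.

For the second, write a closest $k$-monotone function to $f$ as $\sum_j(-1)^{j-1}u_j$, using Lemma 2.1. On each block, replace every $u_j$ by its value at the least point of the block. The new functions are Boolean, monotone and nested, so their alternating sum is the lift of a $k$-monotone function on $[m]^d$.

The blocks split into at most $dm^{d-1}$ chains in the direction $(1,\dots,1)$. Along such a chain, every point of a block precedes every point of the next block. So each $u_j$ is non-constant on at most one block per chain, and it was changed on at most a $d/m$ fraction of the grid. ∎

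*Proof of Theorem 1.3.* Define $\tilde f$ on $[m]^d$ by averaging $f$ over $\lceil(40/\varepsilon)^2\rceil$ independent uniform points in each block. Then $\mathbb E\|\tilde f-\bar f\|_1\le\varepsilon/80$. By Markov's inequality, with probability at least $19/20$,
$$|\Delta_k(\tilde f)-\Delta_k(\bar f)|\le\|\tilde f-\bar f\|_1\le\varepsilon/4.\tag{6}$$

Lemma 2.1 gives $\Delta_k(\tilde f)=\mathbb E\tilde f+\operatorname{opt}(c)$ for $c_j=(-1)^{j-1}(1-2\tilde f)$. Estimate each term within $\pm\varepsilon/4$ with failure probability at most $1/10$, using sampling for the first and Proposition 3.1 for the second. By (6) and Lemma 5.1, the total error is at most $\varepsilon$ with probability at least $3/4$.

We query $f$ only in the blocks where $\tilde f$ is needed. These blocks are chosen non-adaptively, and the total number of queries is $Q(d,k,\varepsilon)$. ∎

## 6 Applications to $L_1$-testing and related properties

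We prove the three items of Corollary 1.4 in turn, with $k=1$ throughout.

**$L_1$ distance.** By [BRY14, Lemma 2.1], the $L_1$ distance of $f\colon[n]^d\to[0,1]$ to the monotone $[0,1]$-valued functions equals
$$\int_0^1\Delta_1(\mathbf 1[f\ge t])\,dt.\tag{7}$$
Sample $O(1/\varepsilon^2)$ uniform thresholds $t$. For each, estimate the integrand of (7) within $\pm\varepsilon/2$, taking the median of $O(\log(1/\varepsilon))$ runs of the algorithm of Theorem 1.3. Output the average. ∎

**Unateness.** A function $f$ is unate if $x\mapsto f(x+z)$ is monotone for some $z\in\mathbb Z_2^d$. Its distance to unateness is therefore $\min_z\Delta_1(f(\cdot+z))$.

Take $\delta=2^{-d}/10$ in Proposition 3.1, and let $x_1,x_2,\dots$ be the random translations. For each $z$, run the algorithm on the cost $1-2f(\cdot+z)$ with the translations $x_1+z,x_2+z,\dots$, which are again independent and uniform. All $2^d$ runs read the same values of $f$. By a union bound, all are accurate with probability at least $9/10$. Output the least estimate plus an estimate of $\mathbb Ef$, computing both with accuracy $\varepsilon/2$. ∎

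**Intersecting families.** Write $\bar x$ for the complement of $x$, and take $c_1(x)=f(\bar x)-f(x)$. By Lemma 2.1,
$$V:=\mathbb Ef+\operatorname{opt}(c)=\min_u\Big(\Pr[f(x)=1,\,u(x)=0]+\Pr[f(x)=1,\,u(\bar x)=1]\Big),$$
where $u$ ranges over monotone Boolean functions. If $f$ is intersecting, taking $u$ to be its upward closure gives $V=0$.

Conversely, for any monotone $u$, the family $\{x:f(x)=1,\ u(x)=1,\ u(\bar x)=0\}$ is intersecting. Indeed, disjoint members $x,y$ would satisfy $x\preceq\bar y$, with $u(x)=1$ and $u(\bar y)=0$. So $f$ is within distance $V$ of an intersecting family. It thus suffices to estimate $V$ within $\pm\varepsilon/3$, which Proposition 3.1 does. ∎

## A Structural results

*Proof of Lemma 2.1.* Let $g$ be $k$-monotone. Let $\phi(x)$ be the greatest length of an alternating chain whose points are all $\preceq x$, allowing the empty chain. Then $\phi$ is monotone and at most $k$. Also $\phi(x)\equiv g(x)\pmod2$, since otherwise $x$ would extend the chain. The functions $u_j=\mathbf 1[\phi\ge j]$ give the decomposition.

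Conversely, given a decomposition, $\phi=\sum_ju_j$ is monotone, at most $k$, and congruent to $g$ modulo $2$. Along an alternating chain, $\phi$ starts at a value of at least $1$ and strictly increases. So the chain has length at most $k$.

Any tuple feasible for $\operatorname{opt}(c)$ is the average, over $\theta\in(0,1)$, of the feasible Boolean tuples $(\mathbf 1[u_j>\theta])_j$. The objective is linear, so some Boolean tuple is optimal. The last assertion now follows from (1). ∎

*Proof of Lemma 2.2.* Write $r_i=v-\Pi_iv$ and $\Phi_i(v)=\frac12\|r_i\|^2$. Each $\Phi_i$ is convex, with gradient $r_i$.

(i) On a single line, the projection is given by the classical formula for isotonic regression [RWD88]:
$$(\Pi v)(a)=\max_{b\le a}\ \min_{b'\ge a}\ \frac{v(b)+\dots+v(b')}{b'-b+1}.\tag{8}$$
In particular, $v\le v'$ implies $\Pi v\le\Pi v'$. Comparing parallel lines shows that $\Pi_j$ maps $\mathcal K_i$ into $\mathcal K_i$. Projections onto convex sets are non-expansive, so
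$$\Phi_i(\Pi_jv)\le\tfrac12\|\Pi_jv-\Pi_j\Pi_iv\|^2\le\Phi_i(v).$$
On the other hand, convexity gives $\Phi_i(\Pi_jv)\ge\Phi_i(v)-\langle r_i,r_j\rangle$. Thus $\langle r_i,r_j\rangle\ge0$ for all $i,j$, and
$$\|\nabla\Phi(v)\|^2=\Big\|\sum_ir_i\Big\|^2\ge\sum_i\|r_i\|^2=2\Phi(v).$$
This holds for every $v$. Consequently $G=\sqrt{2\Phi}$ satisfies $\|\nabla G\|\ge1$ wherever $G>0$.

Fix $\theta\in(0,1)$, and let $w$ minimize $G(w)+\theta\|w-v\|$. If $G(w)>0$, a small step along $-\nabla G(w)$ would lower this quantity. Hence $G(w)=0$, which means that $w$ is monotone. Comparing with the value at $v$ gives $\theta\|w-v\|\le G(v)$. Letting $\theta\to1$ shows that the closed cone of monotone functions is within distance $G(v)$ of $v$.

(ii) The cone $\mathcal K_i$ is invariant under adding any function that does not depend on $x_i$. It follows that $r_i$ is orthogonal to all such functions, and that $\Pi_iv+E_ih\in\mathcal K_i$. Therefore
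$$\Phi_i(v+h)\le\tfrac12\|r_i+D_ih\|^2=\Phi_i(v)+\langle r_i,h\rangle+\tfrac12\|D_ih\|^2 .$$
Summing over $i$ completes the proof. ∎
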